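\documentclass[10pt]{amsart}

\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbF}{\mathbb F}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\calD}{\mathcal D}
\newcommand{\calO}{\mathcal O}
\newcommand{\frakg}{\mathfrak g}
\newcommand{\frakh}{\mathfrak h}
\newcommand{\frakl}{\mathfrak l}
\newcommand{\frakm}{\mathfrak m}
\newcommand{\frakn}{\mathfrak n}
\newcommand{\frakp}{\mathfrak p}
\newcommand{\frakz}{\mathfrak z}
\DeclareMathOperator{\Aut}{Aut}
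\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Fil}{Fil}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\dR}{\mathrm{dR}}

\begin{document}

\title[Orbits of $p$-adic representations]{Orbits of $p$-adic representations under automorphisms of local Galois groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 11S20, 11F80; Secondary 11S25, 20E36}


\keywords{Local Galois group, outer automorphism, anabelian geometry, character variety, de Rham representation}

\begin{abstract}
Let $\Gamma$ be the absolute Galois group of a finite extension $K$ of $\bbQ_p$. We show that the $\Aut(\Gamma)$-orbit of a surjection from $\Gamma$ onto a $p$-adic Lie group with reductive or perfect Lie algebra is open among the homomorphisms with the same cyclotomic part. In the perfect case there are only finitely many orbits of surjections. We deduce that a Zariski-dense representation in a semisimple group has a Zariski-dense orbit in its component of the character variety, and that $\Out(\Gamma)$ is not topologically finitely generated. We determine up to finite index the group by which $\Out(\Gamma)$ acts on the additive group of $K$. Finally, a representation is de Rham after every automorphism of $\Gamma$ if and only if it is potentially ordinary. There is no restriction on $p$ or on $K$.
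\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

By the theorem of Neukirch and Uchida, every automorphism of the absolute Galois group of a number field is induced by an automorphism of fields. The analogous statement for the absolute Galois group $\Gamma$ of a finite extension $K/\bbQ_p$ is false: for odd $p$, Jannsen and Wingberg \cite{JW} found a presentation of $\Gamma$, from which one can read off automorphisms that are not of this kind. The group $\Aut(\Gamma)$ acts on $p$-adic representations by $\rho \mapsto \rho \circ \alpha$. To describe its orbits is to say which features of a Galois representation depend only on the topological group $\Gamma$.

Mochizuki \cite{Moc} proved that an automorphism comes from field theory if and only if it respects the upper ramification filtration. Hoshi \cite{Hos13} proved that this is also equivalent to preserving the class of all Hodge--Tate representations. Less is known about the orbit of a given representation. Hoshi \cite{Hos24} showed that reducible two-dimensional Hodge--Tate representations remain Hodge--Tate under all automorphisms, and gave an irreducible example which does not. Hoshi and Nishio \cite{HN} and Kondo \cite{Kon} studied the action of $\Out(\Gamma)$ on the additive group of $K$, and \cite{Kon} contains further examples. These constructions use explicit automorphisms of the Jannsen--Wingberg presentation.

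We determine the orbits up to finite ambiguity for a class of homomorphisms which includes all semisimple representations. There is one evident constraint. Let
$$ J := \Gal(\overline K / K(\mu_\infty)). $$
Every automorphism of $\Gamma$ preserves $J$ and acts trivially on $\Gamma/J$. So if $\rho : \Gamma \to H$ is a surjection onto a profinite group, the orbit of $\rho$ lies in the compact space
$$ \calD(\rho) := \{ \rho' \in \Hom(\Gamma, H) \mid \rho' \equiv \rho \bmod \rho(J) \}. $$
Our main result says that locally there is no other constraint.

\begin{maintheorem}[Theorem \ref{open}, Corollary \ref{finite}]\label{ThmA}
Let $\rho : \Gamma \to H$ be a surjection onto a compact $p$-adic Lie group. Assume that the Lie algebra $\frakh$ of $H$ is the sum of $[\frakh,\frakh]$ and its center.
\begin{enumerate}
    \item The $\Aut(\Gamma)$-orbit of $\rho$ is open in $\calD(\rho)$.
    \item The $\rho' \in \calD(\rho)$ with $\rho'(J) = \rho(J)$ form finitely many orbits.
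    \item If $\frakh = [\frakh,\frakh]$, then the surjections $\Gamma \to H$ form finitely many orbits.
\end{enumerate}
\end{maintheorem}

The hypothesis holds when $\frakh$ is reductive or perfect, and it cannot be dropped from (1), see Remark \ref{sharp}. The proof uses local duality and finite generation of $\Gamma$, but no presentation, so it applies also to $p=2$. We construct automorphisms by successive approximation, a method which goes back to the classification of Demushkin groups and formations \cite{Lab, Win}. During the approximation we keep track of the image of the fundamental class of $\Gamma$. For surface groups this is the invariant which governs mapping class group orbits of finite quotients in large genus, see \cite{DT}.

The mapping class group of a surface acts ergodically on the components of its compact character varieties \cite{Gol, PX}. We obtain an analog for the rigid analytic space $X_G$ of continuous $G$-pseudocharacters of $\Gamma$, which was constructed by Chenevier \cite{Che} for $\GL_n$ and by Quast \cite{Qua} in general.

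\begin{maintheorem}[Theorem \ref{dense}]\label{ThmB}
Let $G$ be a split semisimple group over the ring of integers of a finite extension $F/\bbQ_p$, and let $\rho : \Gamma \to G(F)$ have Zariski-dense image. Then the Zariski closure of the $\Aut(\Gamma)$-orbit of $\rho$ in $X_G$ contains the irreducible component of $X_G$ through $\rho$.
\end{maintheorem}

Through local class field theory and the logarithm, $\Out(\Gamma)$ acts $\bbQ_p$-linearly on $K$. This action preserves the trace \cite{HN}. We show that up to finite index it preserves nothing else. We do not compute the index.

\begin{maintheorem}[Theorem \ref{additive}, Corollary \ref{notfg}]\label{ThmC}
\leavevmode
\begin{enumerate}
    \item The image of $\Out(\Gamma)$ in $\GL_{\bbQ_p}(K)$ is a compact open subgroup of the stabilizer of the linear form $\Tr_{K/\bbQ_p}$.
    \item The profinite group $\Out(\Gamma)$ surjects onto $\bbZ_p^n$ for every $n$. In particular, it is not topologically finitely generated.
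\end{enumerate}
\end{maintheorem}

Our last result solves the de Rham version of the problem studied in \cite{Hos24}, in every dimension and without any semisimplicity assumption.

\begin{maintheorem}[Theorem \ref{deRham}]\label{ThmD}
Let $\rho$ be a representation of $\Gamma$ on a finite-dimensional $\bbQ_p$-vector space. Then $\rho \circ \alpha$ is de Rham for all $\alpha \in \Aut(\Gamma)$ if and only if $\rho$ is potentially ordinary.
\end{maintheorem}

\textbf{Organization of the paper.} Section \ref{seclift} contains the construction of automorphisms. In Section \ref{secorb} we show that the obstruction to this construction lies in a finite group, and deduce Theorems \ref{ThmA} and \ref{ThmC}. In Section \ref{secrig} we produce analytic discs whose $\bbZ_p$-points lie in a single orbit and prove Theorem \ref{ThmB}. In Section \ref{secdR} we apply Sen theory to these discs and prove Theorem \ref{ThmD}.

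\textbf{Conventions.} Homomorphisms, representations and cochains are continuous. We write $I$ and $P$ for the inertia and wild inertia subgroups of $\Gamma$, and $\chi : \Gamma \to \bbZ_p^\times$ for the cyclotomic character, so $J = I \cap \ker \chi$. We put $\mu := \mu_{p^\infty}$ and denote the invariant map by $\inv : H^2(\Gamma,\mu) \xrightarrow{\sim} \bbQ_p/\bbZ_p$. For local duality we refer to \cite[Chapter VII]{NSW}. The Frattini subgroup of a pro-$p$ group is denoted by $\Phi(-)$. Compact $p$-adic Lie groups are topologically finitely generated and have finite cohomology groups with coefficients in $\bbF_p$ \cite{Laz}.

The group $\Gamma$ is topologically finitely generated \cite[Satz 3.6]{Jan}. Hence every surjective endomorphism of $\Gamma$ is bijective, $\Aut(\Gamma)$ is profinite, and for profinite $H$ the space $\Hom(\Gamma,H)$ is compact for the topology of uniform convergence.

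\section{Construction of automorphisms}\label{seclift}

\subsection{Definitions}

We begin with the well-known constraint from the introduction.

\begin{lemma}\label{cyclo}
Every $\alpha \in \Aut(\Gamma)$ preserves $\chi$ and the subgroups $I$, $P$ and $J$, and induces the identity on $\Gamma/J$.
\end{lemma}

\begin{proof}
By local duality, $\mu_n$ is up to isomorphism the only $\Gamma$-module which is cyclic of order $n$ as a group and whose second cohomology has order $n$. So $\alpha$ preserves the full cyclotomic character $\Gamma \to \widehat{\bbZ}^\times$. Its kernel is $J$, the kernel of its prime-to-$p$ part is $I$, and $P$ is the unique Sylow $p$-subgroup of $I$.
\end{proof}

Put
$$ N_0 := \Phi(P) \cap \ker \chi. $$
Let $N \subseteq N_0$ be a closed normal subgroup of $\Gamma$ and let $\pi_N : \Gamma \to \Gamma/N$ be the projection. The action of $\Gamma$ on $\mu$ factors through $\Gamma/N_0$.

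\begin{definition}
A homomorphism $f : \Gamma \to \Gamma/N$ is \emph{admissible} if its composition with $\Gamma/N \to \Gamma/N_0$ is $\pi_{N_0}$. In this case we define
$$ \inv_f := \inv \circ f^* : H^2(\Gamma/N, \mu) \to \bbQ_p/\bbZ_p. $$
We say that $f$ is \emph{oriented} if it is admissible and $\inv_f = \inv_{\pi_N}$.
\end{definition}

An admissible $f$ is surjective. Indeed, $f(P)$ is a closed subgroup of $P/N$ which surjects onto the Frattini quotient, so $f(P) = P/N$, and $f$ induces the identity on $\Gamma/P$.

\subsection{One step of the approximation}

Let $N' \subsetneq N \subseteq N_0$ be closed normal subgroups of $\Gamma$, such that $A := N/N'$ is a finite simple $\bbF_p[\Gamma]$-module. Write $E := \Gamma/N'$ and $Q := \Gamma/N$, and let $A^D := \Hom(A,\mu)$. Since $P$ is a normal pro-$p$ subgroup, it acts trivially on $A$. So all admissible homomorphisms $\Gamma \to Q$ define the same action of $\Gamma$ on $A$.

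A class $x \in H^2(E,\mu)$ corresponds to an extension $1 \to \mu \to E_x \to E \to 1$. Let $A_x \subseteq E_x$ be the preimage of $A$. The next lemma is the reason for working inside $\Phi(P)$.

\begin{lemma}\label{abelian}
The group $A_x$ is abelian.
\end{lemma}

\begin{proof}
Since $N \subseteq \ker\chi$, the subgroup $\mu$ is central in $A_x$. As $\mu$ is divisible, every $a \in A$ has a lift $\tilde a \in A_x$ with $\tilde a^p = 1$. Let $g \in P/N'$ and let $\tilde g \in E_x$ be a lift. Since $g$ centralizes $A$, we have
$$ \tilde g \tilde a \tilde g^{-1} = \zeta(g) \tilde a $$
for some $\zeta(g) \in \mu$, which does not depend on $\tilde g$. Taking $p$-th powers gives $\zeta(g) \in \mu_p$. The map $\zeta$ is a $1$-cocycle and $P$ acts trivially on $\mu_p$, so $\zeta : P/N' \to \mu_p$ is a homomorphism. It therefore vanishes on $\Phi(P)/N'$, which contains $A$. Hence $\tilde a$ is central in $A_x$.
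\end{proof}

We obtain an exact sequence of $Q$-modules
\begin{equation}\label{Ax}
0 \to \mu \to A_x \to A \to 0.
\end{equation}
It splits as a sequence of abelian groups, so it has a class $r(x) \in H^1(Q, A^D)$. The map $r$ is additive, because the construction commutes with Baer sums. If $r(x) = 0$, then $\mu$ has a complement in $A_x$ which is normal in $E_x$. The quotient of $E_x$ by this complement is an extension of $Q$ by $\mu$ with pullback $E_x$. Thus
\begin{equation}\label{kerr}
\ker r \subseteq \operatorname{im}\big(H^2(Q,\mu) \to H^2(E,\mu)\big).
\end{equation}

\begin{lemma}\label{step}
Every oriented homomorphism $f : \Gamma \to Q$ lifts to an oriented homomorphism $\Gamma \to E$.
\end{lemma}

\begin{proof}
Let $\xi \in H^2(Q,A)$ be the class of $E$. Since $\pi_N$ lifts to $E$, we have $\pi_N^*\xi = 0$. For every $\lambda \in \Hom_\Gamma(A,\mu)$ it follows that
$$ \inv(\lambda_* f^*\xi) = \inv_f(\lambda_*\xi) = \inv_{\pi_N}(\lambda_*\xi) = 0. $$
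By local duality $f^*\xi = 0$, so $f$ has a lift $g : \Gamma \to E$. The other lifts are the products $cg$ with $c \in Z^1(\Gamma,A)$, and they are all admissible.

Let $x \in H^2(E,\mu)$. Choose continuous set-theoretic lifts $\tilde g : \Gamma \to E_x$ and $\tilde c : \Gamma \to A_x$ of $g$ and $c$. Since $A_x$ is abelian, the factor set of $\tilde c\tilde g$ is the sum of the factor set of $\tilde g$ and the coboundary of $\tilde c$, where $\Gamma$ acts on $A_x$ through $f$. So $(cg)^*x - g^*x$ is the image of $c$ under the connecting map of \eqref{Ax}. With a universal sign this reads
\begin{equation}\label{variation}
\inv_{cg}(x) - \inv_g(x) = \pm \inv\big(f^*r(x) \cup c\big).
\end{equation}

Since $f$ is oriented, the homomorphism $\inv_{\pi_{N'}} - \inv_g$ vanishes on the image of $H^2(Q,\mu)$, hence on $\ker r$ by \eqref{kerr}. Since $f$ is surjective, $f^* : H^1(Q,A^D) \to H^1(\Gamma,A^D)$ is injective. As $\bbQ_p/\bbZ_p$ is divisible, we find a homomorphism $\varepsilon : H^1(\Gamma,A^D) \to \bbQ_p/\bbZ_p$ with
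$$ \inv_{\pi_{N'}} - \inv_g = \varepsilon \circ f^* \circ r. $$
By local duality, $\varepsilon$ is given by cup product with a class in $H^1(\Gamma,A)$. So by \eqref{variation} there is a cocycle $c$ with $\inv_{cg} = \inv_{\pi_{N'}}$.
\end{proof}

\subsection{Passage to the limit}

\begin{proposition}\label{lift}
Let $f : \Gamma \to \Gamma/N$ be oriented. Then $f = \pi_N \circ \alpha$ for some $\alpha \in \Aut(\Gamma)$.
\end{proposition}

\begin{proof}
Consider pairs $(N_1,f_1)$, where $N_1 \subseteq N$ is a closed normal subgroup of $\Gamma$ and $f_1 : \Gamma \to \Gamma/N_1$ is an oriented lift of $f$. We order them by lifting. The inverse limit of a chain is again such a pair, because cohomology with coefficients in the discrete module $\mu$ turns inverse limits of groups into direct limits. By Zorn's lemma there is a pair $(N_1,f_1)$ which cannot be lifted further.

Suppose $N_1 \neq 1$. Then $N_1$ has a proper open subgroup which is normal in $\Gamma$. Let $N_2$ be a maximal one. Since $N_1$ is pro-$p$, the quotient $N_1/N_2$ is a simple $\bbF_p[\Gamma]$-module, and Lemma \ref{step} gives a contradiction. So $N_1 = 1$, and $\alpha := f_1$ is a surjective endomorphism of $\Gamma$, hence an automorphism.
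\end{proof}

\section{Orbits of $p$-adic Lie quotients}\label{secorb}

\subsection{Finiteness of the obstruction group}

Fix a surjection $\rho : \Gamma \to H$ onto a compact $p$-adic Lie group with Lie algebra $\frakh$, and assume that
\begin{equation}\label{hyp}
\frakh = [\frakh,\frakh] + \frakz(\frakh),
\end{equation}
where $\frakz(-)$ denotes the center. Put $U := \rho(N_0)$ and $N := N_0 \cap \ker\rho$. We identify $\Gamma/N$ with the image of $(\pi_{N_0},\rho) : \Gamma \to \Gamma/N_0 \times H$. There is an exact sequence
\begin{equation}\label{ext}
1 \to U \to \Gamma/N \to \Gamma/N_0 \to 1.
\end{equation}

\begin{lemma}\label{Uopen}
The subgroup $U$ is open in $\rho(J)$.
\end{lemma}

\begin{proof}
The quotient $\rho(J)/\rho(J \cap P)$ is a compact $p$-adic Lie group of pro-order prime to $p$, so it is finite. The pro-$p$ group $\rho(J\cap P)$ is finitely generated, so its Frattini subgroup is open. That subgroup is $\rho(\Phi(J \cap P))$, and $\Phi(J\cap P) \subseteq N_0 \subseteq J$.
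\end{proof}

\begin{lemma}\label{central}
There is a central element $z \in \Gamma/N$ with $\chi(z) \neq 1$.
\end{lemma}

\begin{proof}
Let $H'$ be the image of $(\rho,\chi) : \Gamma \to H \times \bbZ_p^\times$. Its Lie algebra $\frakh'$ is isomorphic to $\frakh$ or to $\frakh \times \bbQ_p$, so it satisfies \eqref{hyp}. The images of $P$ and $I$ in $H'$ have the same Lie algebra $\frakp$. It contains $[\frakh',\frakh']$, because $\Gamma/I$ is abelian. Therefore
$$ \frakp = [\frakh',\frakh'] + (\frakp \cap \frakz(\frakh')). $$
The differential $d\chi$ is nonzero on $\frakp$ and vanishes on commutators, so there is $Z \in \frakp \cap \frakz(\frakh')$ with $d\chi(Z) = 1$. The group $H'$ acts on $\frakz(\frakh')$ through a finite quotient. After averaging we may assume that $Z$ is fixed by $H'$.

For large $k$, the element $\exp(p^kZ)$ is central in $H'$. It also lies in the image of $\Phi(P)$, since this image is open in the image of $P$. Choose a preimage $\gamma \in \Phi(P)$. Every commutator $[\gamma,\delta]$ with $\delta \in \Gamma$ lies in $\Phi(P) \cap \ker\chi \cap \ker\rho = N$. We take $z := \gamma N$.
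\end{proof}

\begin{lemma}\label{coker}
The inflation map $H^2(\Gamma/N_0,\mu) \to H^2(\Gamma/N,\mu)$ has finite cokernel.
\end{lemma}

\begin{proof}
By the Hochschild--Serre spectral sequence of \eqref{ext}, the cokernel has a filtration with two graded pieces, which are subquotients of
$$ H^1(\Gamma/N_0, H^1(U,\mu)) \qquad\text{and}\qquad H^2(U,\mu). $$
The $p$-torsion subgroup of $H^j(U,\mu)$ is a quotient of the finite group $H^j(U,\mu_p)$. So $H^j(U,\mu)$ is a cofinitely generated $\bbZ_p$-module. If $\Gamma$ has $s$ topological generators, then the first group above is a subquotient of $H^1(U,\mu)^s$. Hence the cokernel is cofinitely generated.

The element $z$ of Lemma \ref{central} acts trivially on $H^2(\Gamma/N,\mu)$, as does every element of $\Gamma/N$. Being central, it also acts by the scalar $\chi(z)$. So the cokernel is killed by $\chi(z) - 1 \neq 0$, and is therefore finite.
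\end{proof}

\subsection{Openness}

\begin{theorem}\label{open}
Under the assumption \eqref{hyp}, the $\Aut(\Gamma)$-orbit of $\rho$ is open in $\calD(\rho)$.
\end{theorem}

\begin{proof}
By Lemma \ref{cyclo}, $\Aut(\Gamma)$ acts on $\calD(\rho)$ by homeomorphisms. So it suffices to show that the orbit contains every $\rho' \in \calD(\rho)$ which is close to $\rho$. By Lemma \ref{Uopen} we may assume that $\rho' \equiv \rho \bmod U$. Then $f := (\pi_{N_0},\rho')$ takes values in $\Gamma/N$ and is admissible. In particular, $\inv_f$ and $\inv_{\pi_N}$ agree on the image of $H^2(\Gamma/N_0,\mu)$.

By Lemma \ref{coker}, this image and the classes of finitely many cocycles $x_1,\dots,x_m$ generate $H^2(\Gamma/N,\mu)$. The $x_i$ are locally constant functions on $\Gamma/N \times \Gamma/N$. So if $\rho'$ is close enough to $\rho$, then $f^*x_i = \pi_N^*x_i$ as functions on $\Gamma \times \Gamma$, and $f$ is oriented. By Proposition \ref{lift} we have $f = \pi_N \circ \alpha$ for an automorphism $\alpha$. Projecting to $H$ gives $\rho' = \rho\circ\alpha$.
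\end{proof}

\begin{corollary}\label{finite}
Under the assumption \eqref{hyp}, the $\rho' \in \calD(\rho)$ with $\rho'(J) = \rho(J)$ form finitely many orbits. If $\frakh$ is perfect, then the surjections $\Gamma \to H$ form finitely many orbits.
\end{corollary}

\begin{proof}
Both sets are closed in $\Hom(\Gamma,H)$, since their defining conditions can be checked in the finite quotients of $H$. So they are compact, and it is enough to see that all orbits in them are open. A member $\rho'$ of the first set is surjective and satisfies $\calD(\rho') = \calD(\rho)$, so Theorem \ref{open} applies to it. If $\frakh$ is perfect and $\rho'$ is any surjection, then $H/\rho'(J)$ is abelian with perfect Lie algebra, hence finite. So $\calD(\rho')$ is open in $\Hom(\Gamma,H)$, and Theorem \ref{open} applies again.
\end{proof}

\begin{remark}\label{sharp}
Theorem \ref{open} fails without \eqref{hyp}. Suppose $K \neq \bbQ_p$ and let $\kappa \in Z^1(\Gamma,\bbZ_p(1))$ be a Kummer cocycle of $p$. By class field theory there is a homomorphism $\lambda : \Gamma \to \bbZ_p$ with $\lambda(J) \neq 0$ and $\lambda \cup \kappa = 0$. Consider $\rho = \big(\lambda, \left(\begin{smallmatrix} \chi & \kappa \\ 0 & 1\end{smallmatrix}\right)\big)$. The vanishing of the cup product persists on the orbit of $\rho$. It is destroyed by adding to $\lambda$ an arbitrarily small nonzero unramified homomorphism. Such a perturbation lies in $\calD(\rho)$, as $\rho(J)$ is open in $\bbZ_p \times \bbZ_p(1)$.
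\end{remark}

\subsection{The action on the additive group}

Let $L/K$ be a finite Galois extension with group $\Delta$, and let $\Gamma_L \subseteq \Gamma$ be its absolute Galois group. Let $\Aut_L(\Gamma)$ be the group of automorphisms which preserve $\Gamma_L$ and induce the identity on $\Delta$. It acts $\Delta$-equivariantly on the image $\calO_L^\times$ of inertia in $\Gamma_L^{\mathrm{ab}}$. Through the logarithm it acts on $L \cong \calO_L^\times \otimes_{\bbZ} \bbQ$. On $\calO_L^\times$ the character $\chi$ is the norm to $\bbQ_p$ or its inverse, depending on the normalization of the reciprocity map. So by Lemma \ref{cyclo} the action is through the group
$$ S_L := \{ g \in \GL_{\bbQ_p[\Delta]}(L) \mid \Tr_{L/\bbQ_p} \circ\, g = \Tr_{L/\bbQ_p} \}. $$

\begin{theorem}\label{additive}
The image of $\Aut_L(\Gamma)$ is a compact open subgroup of $S_L$.
\end{theorem}

\begin{proof}
Compactness is clear. Let $M$ be the largest torsion-free abelian pro-$p$ quotient of $\Gamma_L$, and let $\rho : \Gamma \to H$ be the quotient by the kernel of $\Gamma_L \to M$. Then $H$ is an extension of $\Delta$ by $M$ and has abelian Lie algebra. As a $\Delta$-module, $M[1/p] = L \oplus \bbQ_p$, where the second summand is spanned by the image of $p \in L^\times$. The Lie algebra of $\rho(J)$ is $L^0 := \ker \Tr_{L/\bbQ_p}$. Since $H^2(\Delta, M[1/p]) = 0$, the inclusion $M \to M[1/p]$ extends to a cocycle $e : H \to M[1/p]$.

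For $g \in S_L$ let $\phi : M[1/p] \to L^0$ be equal to $g - 1$ on $L$ and to zero on $\bbQ_p$. If $g$ is close to $1$, then the cocycle $\phi \circ e$ takes values in a small open subgroup of $\rho(J) \cap M$. So
$$ \rho'(\gamma) := \phi(e(\rho(\gamma))) \cdot \rho(\gamma) $$
defines an element of $\calD(\rho)$ close to $\rho$. By Theorem \ref{open}, $\rho' = \rho\circ\alpha$ for an automorphism $\alpha$. This $\alpha$ induces the identity on $\Delta$ and the map $1 + \phi$ on $M$. Hence it acts on $L$ by $g$.
\end{proof}

Part (1) of Theorem \ref{ThmC} is the case $L = K$.

\begin{corollary}\label{notfg}
For every $n \geq 1$ there is a surjection $\Out(\Gamma) \to \bbZ_p^n$.
\end{corollary}

\begin{proof}
Let $L/K$ be unramified of degree $n+1$. By Lemma \ref{cyclo} we have $\Aut_L(\Gamma) = \Aut(\Gamma)$. The module $L$ is free of rank $d := [K:\bbQ_p]$ over the commutative ring $\bbQ_p[\Delta]$, so there is a determinant $S_L \to \bbQ_p[\Delta]^\times$. The units $u$ of augmentation $1$ form an $n$-dimensional subgroup of $S_L$, and the determinant of $u$ is $u^d$. By Theorem \ref{additive}, the image of $\Aut(\Gamma)$ in $\bbQ_p[\Delta]^\times$ is a compact abelian $p$-adic Lie group of dimension at least $n$. It surjects onto $\bbZ_p^n$. Inner automorphisms act on $L$ through the finite group $\Delta$, so they map to zero.
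\end{proof}

\section{Orbits in the character variety}\label{secrig}

\subsection{Analytic discs}

Let $\rho : \Gamma \to \GL(W)$ be a representation on a finite-dimensional $\bbQ_p$-vector space, such that $\frakh := \Lie \rho(\Gamma)$ is reductive. Put $\frakn := \Lie\rho(J)$. This is an ideal of $\frakh$ containing $[\frakh,\frakh]$, and $\Gamma$ acts on it by conjugation. Let $\bbQ_p\langle t\rangle$ be the Tate algebra.

\begin{lemma}\label{disc}
Let $c \in Z^1(\Gamma,\frakn)$. There is a continuous map
$$ c_t = \sum_{k \geq 1} c_kt^k : \Gamma \to \frakn \otimes \bbQ_p\langle t \rangle $$
with the following properties.
\begin{enumerate}
    \item $c_1 = p^ac$ for some integer $a$.
    \item $\rho_t := \exp(c_t)\rho$ is a representation of $\Gamma$ over $\bbQ_p\langle t\rangle$.
    \item The specializations of $\rho_t$ at the points of $\bbZ_p$ lie in the $\Aut(\Gamma)$-orbit of $\rho$.
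\end{enumerate}
\end{lemma}

\begin{proof}
Choose a $\Gamma$-stable lattice $\frakl \subseteq \frakn$ with $[\frakl,\frakl] \subseteq p^2\frakl$. The degree $n$ part of the Campbell--Hausdorff series $x * y$ is $p^{-2(n-1)}$ times a $\bbZ_p$-linear combination of Lie monomials, so each of its terms preserves $\frakl$. The element $z$ of Lemma \ref{central} acts on $\frakn^*(1)$ by the scalar $\chi(z) \neq 1$. By local duality $H^2(\Gamma,\frakn) = 0$, so $H^2(\Gamma,\frakl)$ is killed by some power $p^e$.

After scaling we may assume that $c_1 := c$ takes values in $\frakl$. We solve the equation
$$ c_t(\gamma\delta) = c_t(\gamma) * \gamma c_t(\delta) $$
degree by degree, in such a way that $c_k$ takes values in $p^{-e(k-1)}\frakl$. Suppose $k \geq 2$ and $c_1,\dots,c_{k-1}$ solve the equation modulo $t^k$. They define a homomorphism modulo $t^k$, and the equation in degree $k$ says that the coboundary of $c_k$ is a certain $2$-cocycle $b_k$, the obstruction to lifting this homomorphism. The cocycle $b_k$ is a sum of Campbell--Hausdorff terms in $c_{k_1},\dots,c_{k_n}$ with $n \geq 2$ and $k_1 + \dots + k_n = k$. So it takes values in $p^{-e(k-2)}\frakl$, and by the choice of $e$ a suitable $c_k$ exists.

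Now replace $t$ by $p^bt$ for large $b$. Then $c_t$ converges, and it takes values in an arbitrarily small multiple of $\frakl \otimes \bbZ_p\langle t\rangle$. This gives (1) and (2). The specializations of $\rho_t$ at the points of $\bbZ_p$ lie in a small neighborhood of $\rho$ in $\calD(\rho)$, so (3) follows from Theorem \ref{open}.
\end{proof}

\subsection{Zariski density}

Let $G$ and $F$ be as in Theorem \ref{ThmB} and let $\frakg$ be the Lie algebra of $G_F$. We need two facts about $X_G$.
\begin{enumerate}
    \item It represents the functor of continuous $G$-pseudocharacters on affinoid $F$-algebras \cite[\S 6]{Qua}. In particular, a representation $\Gamma \to G(F\langle t\rangle)$ defines a morphism from the closed unit disc to $X_G$.
    \item At the point attached to a representation $\rho : \Gamma \to G(F)$ with Zariski-dense image, the completed local ring of $X_G$ is the universal deformation ring of $\rho$ \cite[\S 5.5, \S 7.3]{Qua}.
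\end{enumerate}

\begin{theorem}\label{dense}
Let $\rho : \Gamma \to G(F)$ have Zariski-dense image, and let $x \in X_G$ be the attached point. Then $X_G$ is smooth at $x$, and every closed analytic subset which contains the $\Aut(\Gamma)$-orbit of $x$ contains the irreducible component through $x$.
\end{theorem}

\begin{proof}
The $\Gamma$-stable subspaces of $\frakg$ are its ideals, so $\frakg$ has no one-dimensional quotient. Thus $H^2(\Gamma,\frakg) = 0$, and the completed local ring $R$ at $x$ is a power series ring over $F$ with tangent space $H^1(\Gamma,\frakg)$.

Let $\frakh \subseteq \frakg$ be the $\bbQ_p$-Lie algebra of $\rho(\Gamma)$. Its $F$-span is an ideal. This ideal is $\frakg$, because $\Gamma$ has infinite image in every simple quotient of $G$. The radical of $\frakh$ spans a solvable ideal of $\frakg$, so $\frakh$ is semisimple and $\frakn = \frakh$. The surjection $\frakh \otimes_{\bbQ_p} F \to \frakg$ of semisimple representations splits. Hence the image $T$ of $H^1(\Gamma,\frakh)$ is a $\bbQ_p$-subspace which spans $H^1(\Gamma,\frakg)$ over $F$. Such a subspace is Zariski dense.

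Let $Y$ be a closed analytic subset containing the orbit, and let $h \in R$ lie in the ideal of $Y$. Choose an embedding $G(F) \subseteq \GL_n(\bbQ_p)$ by restriction of scalars. For $c \in Z^1(\Gamma,\frakh)$, Lemma \ref{disc} gives a representation $\rho_t : \Gamma \to G(F\langle t\rangle)$. The associated morphism from the disc to $X_G$ sends the Zariski-dense subset $\bbZ_p$ into $Y$, so it factors through $Y$. Its derivative at $0$ is a nonzero multiple of the class of $c$. If $h \neq 0$, it follows that the homogeneous part of lowest degree of $h$ vanishes on $T$, which is impossible. So $Y$ contains a neighborhood of $x$, and hence the irreducible component through $x$.
\end{proof}

\section{De Rham representations}\label{secdR}

Let $C$ be the completion of $\overline K$ and let $K_0$ be the maximal unramified extension of $\bbQ_p$ in $K$. All representations in this section are over $\bbQ_p$.

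\subsection{A nonvanishing lemma}

\begin{lemma}\label{nonvanishing}
Let $\rho : \Gamma \to \GL(W)$ be semisimple and Hodge--Tate, and assume that $\frakn := \Lie\rho(J)$ is nonzero. Then the map $H^1(\Gamma,\frakn) \to H^1(\Gamma,\End(W) \otimes C)$ is nonzero.
\end{lemma}

\begin{proof}
We first find a subrepresentation $\frakm \subseteq \frakn$, an element $y \in (\frakm^* \otimes C)^\Gamma$ and a $\Gamma$-invariant homogeneous polynomial $q$ on $\frakm^*$ of degree $k > 0$, such that $q(y) \neq 0$. Recall that $\frakn$ is an ideal in the reductive Lie algebra of $\rho(\Gamma)$.

If $\frakn$ is abelian, then it is central and $\Gamma$ acts on $\frakm := \frakn$ through a finite quotient. By Hilbert's Theorem 90 there is an invariant $y \neq 0$. The invariant polynomials of a finite group separate $y$ from $0$, so $q$ exists.

Otherwise $\frakm := [\frakn,\frakn]$ is a nonzero semisimple Lie algebra. We identify it with its dual by the Killing form. The Hodge--Tate decomposition is a grading of the Lie algebra $\frakm \otimes C$. Since all derivations are inner, the part of degree zero is nonzero. It is spanned by $\Gamma$-invariant vectors, and the Killing form is nondegenerate on it. So we can take for $q$ the Killing form.

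Now suppose that the map in the statement is zero. Since $\End(W)$ is semisimple, the map $H^1(\Gamma,\frakm) \to H^1(\Gamma,\frakm\otimes C)$ is zero as well. Consider the exact sequence of Banach representations \cite[\S 1]{CF}
$$ 0 \to \bbQ_p(1) \to (B_{\cris}^+)^{\varphi = p} \xrightarrow{\ \theta\ } C \to 0. $$
Write $\partial$ for the connecting maps of this sequence and of its tensor product with $\frakm^*$. For every $x \in H^1(\Gamma,\frakm)$ we have
$$ x \cup \partial y = \pm\, \partial(x \cup y) = 0 \quad\text{in } H^2(\Gamma,\bbQ_p(1)), $$
because $x \cup y \in H^1(\Gamma,C)$ depends only on the image of $x$ in $H^1(\Gamma,\frakm\otimes C)$. By local duality $\partial y = 0$. So $y$ lifts to a $\Gamma$-invariant element $\tilde y \in \frakm^* \otimes (B_{\cris}^+)^{\varphi=p}$. Then $q(\tilde y)$ lies in $(B_{\cris}^+)^\Gamma = K_0$ and satisfies $\varphi(q(\tilde y)) = p^kq(\tilde y)$. Since $\varphi$ is an isometry of $K_0$, we get $q(\tilde y) = 0$. Applying $\theta$ gives $q(y) = 0$, a contradiction.
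\end{proof}

\subsection{Classification}

\begin{definition}
A representation $V$ is \emph{ordinary} if it has an exhaustive and separated decreasing filtration by subrepresentations $\Fil^iV$, such that inertia acts on $\Fil^iV/\Fil^{i+1}V$ by $\chi^i$. It is \emph{potentially ordinary} if its restriction to some open subgroup of $\Gamma$ is ordinary.
\end{definition}

We use the following facts about the Sen operator \cite{Sen80}. A representation is Hodge--Tate if and only if its Sen operator is semisimple with integer eigenvalues. The operator depends only on the restriction to an open subgroup of $I$, and it vanishes if and only if $I$ has finite image. We also need the operator in families \cite[\S 4.1]{BC}: to a representation $W_t$ over $\bbQ_p\langle t\rangle$ one attaches an endomorphism of a finite free module over $L\langle t\rangle$, for some finite extension $L/K$. Its reduction modulo any nonzero ideal of $\bbQ_p\langle t\rangle$ is the Sen operator of the corresponding quotient of $W_t$.

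\begin{theorem}\label{deRham}
Let $V$ be a representation of $\Gamma$. The pullback $\alpha^*V$ is de Rham for all $\alpha \in \Aut(\Gamma)$ if and only if $V$ is potentially ordinary.
\end{theorem}

\begin{proof}
Ordinary representations are semistable \cite{PR}, so potentially ordinary representations are de Rham. By Lemma \ref{cyclo}, being potentially ordinary is preserved by automorphisms. This proves one direction. Assume from now on that all $\alpha^*V$ are de Rham. Let $\rho : \Gamma \to \GL(W)$ be an irreducible subquotient of $V$. All members of the orbit of $\rho$ are then de Rham.

\underline{Step 1: $\rho(J)$ is finite.} Let $\frakn := \Lie\rho(J)$ and $c \in Z^1(\Gamma,\frakn)$. Let $W_t$ be the family given by Lemma \ref{disc} and let $\Theta$ be its Sen operator. All specializations at points of $\bbZ_p$ are Hodge--Tate. Since $\bbZ_p$ is uncountable, there is an $m$ such that infinitely many of them have weights in $[-m,m]$. A nonzero element of $L\langle t\rangle$ has only finitely many zeros, so
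$$ \prod_{i=-m}^m (\Theta - i) = 0. $$
Thus $W_t/t^2W_t$ is Hodge--Tate. It is an extension of $W$ by $W$ with class $p^ac$, and it splits after tensoring with $C$. So $c$ maps to zero in $H^1(\Gamma,\End(W)\otimes C)$. As $c$ was arbitrary, Lemma \ref{nonvanishing} shows that $\frakn = 0$.

\underline{Step 2: an open subgroup of $I$ acts on $W$ by a power of $\chi$.} By Step 1 there is an open subgroup $I' \subseteq I$, normal in $\Gamma$, on which $\rho$ factors through $\chi$. After shrinking $I'$ we have
$$ \rho(\gamma) = \exp(\log\chi(\gamma) \cdot Z) \qquad (\gamma \in I') $$
for a unique $Z \in \End(W)$. By uniqueness $Z$ commutes with $\rho(\Gamma)$. It is the Sen operator of $W$, so it is semisimple with integer eigenvalues. Since $W$ is irreducible, $Z$ is multiplication by an integer.

\underline{Step 3: ordering the constituents.} From here on we use only Step 2 and the fact that $V$ is de Rham. So we may replace $K$ by a finite extension and assume that $V$ has a filtration with graded pieces $W_j(i_j)$, where the $W_j$ are unramified.

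For a de Rham representation $X$, the group $H^1_g(\Gamma,X)$ of de Rham extensions has dimension
$$ \dim D_{\dR}(X)/\Fil^0 + \dim X^\Gamma + \dim D_{\cris}(X^*(1))^{\varphi = 1} $$
over $\bbQ_p$, by \cite[\S 3]{BK}. Suppose that $X = X_0(-n)$ with $X_0$ unramified and $n > 0$. The first two terms clearly vanish. The third vanishes because $\varphi$ has slope $-(n+1)$. Hence every de Rham extension
$$ 0 \to W_j(i_j) \to V' \to W_k(i_k) \to 0 $$
with $i_j < i_k$ splits. Subquotients of $V$ are de Rham, so we can exchange adjacent graded pieces until the larger twists occur as subobjects. We obtain a decreasing filtration $\Fil^iV$, such that $(\Fil^iV/\Fil^{i+1}V)(-i)$ is a successive extension of unramified representations. Being Hodge--Tate, this representation has vanishing Sen operator, so inertia acts on it through a finite quotient. Therefore $V$ is potentially ordinary.
\end{proof}

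\end{document}
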